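\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{re}[thm]{Result}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ETF}{ETF}
\DeclareMathOperator{\TE}{TE}

\begin{document}
\title{Two-Eigenvalue Matrices and Equiangular Tight Frames of Every Asymptotic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n>d$ be positive integers. An $\ETF(d,n)$, or equiangular tight frame, is a system of $n$ unit
vectors in $\C^d$ whose pairwise inner products all have absolute value $\sqrt{(n-d)/(d(n-1))}$.
Its redundancy is $n/d$. By filling the blocks of a Gram matrix with rank one matrices made from
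characters, or from columns of Hadamard matrices, we prove that
\begin{itemize}
\item[(i)] every real number $\rho>1$ is a limit of redundancies of real equiangular tight frames, and
\item[(ii)] for every $k\ge 3$ and all sufficiently large $S$ with $k\mid S(S+1)$, there is an $\ETF(d,n)$ with
$d=S((k-1)S-1)/k$ and $n=(S-1)((k-1)S-1)$.
\end{itemize}
The divisibility condition in (ii) is necessary. The frames constructed for (i) also show that the Welch bound
for packing $n$ lines in $\R^d$ or $\C^d$ is asymptotically sharp whenever $n/d$ tends to a limit in $(1,\infty)$.
\end{abstract}


\section{Introduction}
Let $n>d$ be positive integers. The \textbf{coherence} of unit vectors $\varphi_1,\ldots,\varphi_n\in\C^d$ is
$\max_{i\ne j}|\langle\varphi_i,\varphi_j\rangle|$. By the Welch bound \cite{wel}, it is at least
\begin{equation} \label{welch}
\beta(d,n)=\sqrt{\frac{n-d}{d(n-1)}}.
\end{equation}
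If $|\langle\varphi_i,\varphi_j\rangle|=\beta(d,n)$ for all $i\neq j$, the vectors form an
\textbf{equiangular tight frame}, or an {\boldmath$\ETF(d,n)$}. The frame is \textbf{real} if its vectors lie in
$\R^d$, and $n/d$ is its \textbf{redundancy}. Background and applications can be found in \cite{str},
and \cite{tab} collects many of the known constructions.

\medskip

\begin{remark} \label{naimark}
If a (real) $\ETF(d,n)$ exists, then so does a (real) $\ETF(n-d,n)$, its Naimark complement \cite{tab}.
\end{remark}

\medskip

We are concerned with large frames of bounded redundancy. An important source of these is the following
construction of Fickus, Mixon, and Tremain \cite{fmt}, whose real case goes back to Goethals and Seidel \cite{gs}.

\begin{re} \label{steiner}
Suppose there is a $2$-$(L,k,1)$ design in which every point lies on $K-1$ blocks. Then there is an
$\ETF(L(K-1)/k,LK)$. It can be chosen real if a real Hadamard matrix of order $K$ exists.
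\end{re}

As $K$ grows, the redundancy of these frames tends to the integer $k$, and that of their complements to $k/(k-1)$.
Other constructions add some special limits. For example, the difference sets of Chen \cite{che} give
$2q/(q-1)$ for certain prime powers $q$. However, all limits we are aware of lie in a nowhere dense set.
This leaves open which redundancies equiangular tight frames can have asymptotically. It also leaves open whether
(\ref{welch}) is asymptotically the true optimum for packing about $\rho d$ lines in dimension $d$, for a
given $\rho>1$. The best general result known to us, due to Fickus, Jasper, and Mixon \cite{fjm}, determines the
optimal coherence in this range up to a constant factor.

\medskip

We answer both questions. Every $\rho>1$ is a limit of redundancies of \textit{real} equiangular tight
frames (Corollary \ref{dense}). Moreover, these frames occur in so many sizes that the optimal coherence is
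$(1+o(1))\beta(d,n)$ whenever $n/d\to\rho$ (Theorem \ref{sharp}).

\medskip

Our method resembles the construction of group invariant Butson Hadamard matrices from bilinear forms by
Do Duc and Schmidt \cite{ds}. Its mechanism is easiest to see when their subgroup $U$ equals its own
orthogonal complement. Cutting the matrix along the cosets of $U$ then gives blocks of rank one, each a scalar
multiple of $\chi\chi^*$ for a character $\chi$ of $U$ supplied by the bilinear form. All entries thus have the same
absolute value. Orthogonality holds because every character occurs exactly once in each row and column of blocks.
We also use rank one blocks, but allow a character to occur many times in a row of blocks. The resulting cross terms
are made to cancel by a fixed sparse matrix with two eigenvalues, and this matrix determines the limiting redundancy.

\medskip

Blocks built from characters or Hadamard matrices also appear in McFarland's difference sets \cite{mcf} and in the
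mutually unbiased bases of Wocjan and Beth \cite{wb}. The closest earlier constructions are Result \ref{steiner},
its variation in \cite{tre}, and the combination of frames with group divisible designs in \cite{fj}.
Result \ref{steiner} is the case of our method in which the sparse matrix is made of all-one and zero blocks.
With constant diagonal, our sparse matrices correspond to signed graphs and unit gain graphs with two
eigenvalues, see \cite{wvd}.

\medskip

Finally, we settle the asymptotic existence problem for the frames of type $(k,-1,S)$ introduced by Fickus and
Jasper \cite{fj}. They observed that many known frames have type $(k,1,S)$ or $(k,-1,S)$. The first type is
that of Result \ref{steiner}, so its asymptotic existence follows from Wilson's theorem \cite{wil}. For the second type
with $k\ge4$, the constructions in \cite{fj,may} cover only special values of $k$ and $S$. We show that, for every $k\geq 3$,
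the obvious necessary condition is sufficient for all large $S$ (Theorem \ref{negative}).

\medskip

All our existence results are asymptotic and rely on a graph decomposition theorem with very large thresholds.
They do not decide small open cases, and we do not claim that a prescribed rational redundancy is attained exactly.


\section{The Construction}
Write $\zeta_e=\exp(2\pi i/e)$. A \textbf{Hadamard matrix} of order $K$ is a complex $K\times K$ matrix $H$ with
entries of absolute value $1$ and $HH^*=KI$. If $f:U\times U\to\Z_e$ is a nondegenerate bilinear form on an
abelian group $U$ of order $K$, then
\begin{equation} \label{form}
H=\left(\zeta_e^{f(g,h)}\right)_{g,h\in U}
\end{equation}
is a Hadamard matrix whose columns are the characters of $U$. Taking $U=\Z_K$ and $f(g,h)=gh$, we see that every order
occurs. For real frames we use Paley's real Hadamard matrices \cite{pal}, which have order $q+1$ for any prime
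$q\equiv 3\pmod 4$.

\medskip

Let $r$ be a positive integer. A Hermitian matrix $M$ is a \textbf{two-eigenvalue matrix}, or a
{\boldmath$\TE(r)$} \textbf{matrix}, if $M^2=rM$ and every off-diagonal entry of $M$ has absolute value $0$ or $1$.
Direct sums of $\TE(r)$ matrices are again $\TE(r)$ matrices. The \textbf{graph} of $M$ has the row indices
of $M$ as vertices, two distinct indices $x,y$ being adjacent if $M_{x,y}\neq 0$. Comparing diagonal entries in
$M^2=rM$ gives
\begin{equation} \label{degree}
\deg(x)=M_{x,x}(r-M_{x,x}).
\end{equation}

\begin{lem} \label{gram}
Let $G$ be a $\TE(r)$ matrix of order $n\geq 2$ with constant diagonal $S$ and without zero entries off the diagonal.
Then there is an $\ETF(nS/r,n)$, which is real if $G$ is real.
\end{lem}

\begin{proof}
By (\ref{degree}), we have $n-1=S(r-S)$ and thus $0<S<r$. As $G/r$ is an orthogonal projection, its rank is
its trace $d=nS/r$. Hence $G/S$ is the Gram matrix of $n$ unit vectors in $\C^d$, or in $\R^d$ if $G$ is real.
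Their pairwise inner products have absolute value $1/S$, and $\beta(d,n)^2=(r-S)/(S(n-1))=1/S^2$.
\end{proof}

\medskip

The next theorem is the rank one block construction. We will use it both to build auxiliary matrices and to
obtain the frames themselves.

\begin{thm} \label{blocks}
Let $H$ be a Hadamard matrix of order $K\ge2$. Let $M=(B_{ij})_{i,j=1}^L$ be a $\TE(r)$ matrix which is
partitioned into $K\times K$ blocks $B_{ij}$ such that
\begin{itemize}
\item[$(i)$] $B_{ii}$ is a diagonal matrix with $K-1$ diagonal entries $u_i$ and one diagonal entry
$u_i+\eps_i$, where $\eps_i\in\{0,1,-1\}$, and
\item[$(ii)$] for $i\neq j$, the block $B_{ij}$ has at most one nonzero entry.
\end{itemize}
Then $G=(HB_{ij}H^*)_{i,j=1}^L$ is a $\TE(Kr)$ matrix whose $i$th diagonal block has constant diagonal
$u_iK+\eps_i$. If $\eps_i\neq0$ for all $i$ and $B_{ij}\neq0$ for all $i\neq j$, then $G$ has no zero entry off
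the diagonal.
\end{thm}

\begin{proof}
We have $G=QMQ^*$ with $Q=I_L\otimes H$. Since $Q^*Q=KI$, the matrix $G$ is Hermitian and satisfies
$G^2=KQM^2Q^*=KrG$.

\medskip

Let $h_1,\ldots,h_K$ be the columns of $H$. Suppose that $i\neq j$ and that $B_{ij}$ has a nonzero entry $c$ in position
$(x,y)$. Then $|c|=1$ and
$$
HB_{ij}H^*=c\,h_xh_y^*,
$$
so all entries of this block have absolute value $1$. If the entry $u_i+\eps_i$ of $B_{ii}$ is in position $(x,x)$, then
$$
HB_{ii}H^*=u_iKI+\eps_i\,h_xh_x^*.
$$
The diagonal entries of this block equal $u_iK+\eps_i$, and the others have absolute value $|\eps_i|$.
All assertions follow.
\end{proof}

\medskip

To arrange that every block is nonzero, we use a theorem stated by Gustavsson \cite{gus}.
A proof is given by Barber, K\"uhn, Lo, and Osthus \cite{bklo}. We only need it for regular graphs.

\begin{re} \label{decomp}
Let $\Gamma$ be a regular graph of degree $w\ge1$. There are $\gamma>0$ and $L_0$ with the following property.
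Let $\Delta$ be a graph with $L\ge L_0$ vertices and minimum degree at least $(1-\gamma)L$. Suppose that all degrees of
$\Delta$ are divisible by $w$ and that its number of edges is divisible by that of $\Gamma$.
Then the edge set of $\Delta$ can be partitioned into copies of $\Gamma$.
\end{re}

\begin{thm} \label{main}
Let $u,v,m$ be positive integers, $r=u+v$, and $\eps\in\{1,-1\}$. Let $M_0$ be a $\TE(r)$ matrix of order $m_0$
with constant diagonal $u$. The following holds for all $K$ which are sufficiently large in terms of $M_0$ and $m$. Set
$$
L=uvK+\eps(v-u).
$$
Suppose there is a $\TE(r)$ matrix $M_1$ such that
\begin{itemize}
\item[$(i)$] the diagonal of $M_1$ consists of $L$ entries $u+\eps$ and $t$ entries $u$, where $m_0$ divides $L(K-1)-t$, and
\item[$(ii)$] $M_1$ is a direct sum of matrices of order at most $m$, each of which has a diagonal entry $u+\eps$.
\end{itemize}
Then there is an $\ETF(d,n)$ with
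\begin{equation} \label{param}
d=\frac{L(uK+\eps)}{r}\quad\text{and}\quad n=LK.
\end{equation}
It can be chosen real if $M_0$ and $M_1$ are real and a real Hadamard matrix of order $K$ exists.
\end{thm}

\begin{proof}
Call an index \textit{special} if its diagonal entry is $u+\eps$ and \textit{ordinary} if it is $u$.
Let $P$ be a set of $L$ points. We first construct a map $\pi$ from the indices of $M_1$ to $P$ such that
\begin{itemize}
\item[(a)] $\pi$ maps the special indices bijectively onto $P$,
\item[(b)] $\pi$ is injective on each summand of $M_1$, and the images of two different summands have at most one common point,
\item[(c)] every point is the image of at most $2m$ ordinary indices.
\end{itemize}
Start with any bijection as in (a), and then place the ordinary indices one at a time. When placing an index of a
summand $A$, we avoid two kinds of points. The first are the points which already carry $2m$ ordinary indices.
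As $t\le mL$ by (ii), there are at most $L/2$ of these. The second are the points in the current image of any summand
whose current image meets that of $A$. This includes $A$ itself, as $A$ has a special index. The image of $A$ has
at most $m$ points, each of which lies in at most $2m+1$ images. So there are at most $m^2(2m+1)$ points of
the second kind. For large $L$, some point remains available, and choosing it preserves (b) and (c).

\medskip

By (b), the edges of the graph of $M_1$ are mapped to distinct $2$-subsets of $P$. Let $\Delta$ be the graph on $P$ whose edges
are all other $2$-subsets. Suppose that $z\in P$ carries $t_z$ ordinary indices. By (\ref{degree}), the degree
of $z$ in $\Delta$ is
\begin{equation} \label{left}
L-1-(u+\eps)(v-\eps)-t_zuv=uv(K-1-t_z).
\end{equation}
By (c), this differs from $L$ by an amount which is bounded independently of $K$. Summing (\ref{left}) over $z$, we see that
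$\Delta$ has $uv(L(K-1)-t)/2$ edges. The graph $\Gamma$ of $M_0$ is regular of degree $uv$ by (\ref{degree}), so it has
$uvm_0/2$ edges. In view of (i), Result \ref{decomp} partitions the edges of $\Delta$ into copies of $\Gamma$ if $K$ is large.
By (\ref{left}), the point $z$ lies in exactly $K-1-t_z$ of these copies.

\medskip

Let $M$ be the direct sum of $M_1$ and of one copy of $M_0$ for each copy of $\Gamma$. Extend $\pi$ to all indices of $M$
using the embeddings of $\Gamma$ into $\Delta$. Then every fiber of $\pi$ consists of one special and $K-1$ ordinary
indices. No edge of the graph of $M$ lies inside a fiber, as $\pi$ is injective on each summand. Any two
fibers are joined by exactly one edge.

\medskip

Order the indices of $M$ by fibers and apply Theorem \ref{blocks} with $u_i=u$ and $\eps_i=\eps$ for all $i$. This gives a
$\TE(Kr)$ matrix of order $LK$ with constant diagonal $uK+\eps$ and no zero entry off the diagonal.
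It is real if $M_0$, $M_1$, and $H$ are real. Lemma \ref{gram} completes the proof.
\end{proof}

\medskip

The redundancy of the frames (\ref{param}) tends to $r/u$. It remains to find real two-eigenvalue matrices for a dense
set of such ratios, with orders that allow $K$ to be the order of a real Hadamard matrix.

\medskip

A \textbf{signed frame with bound} {\boldmath$r$} is a matrix $F$ with entries in $\{0,1,-1\}$ such that $F^TF=rI$ and
any two rows in different positions have inner product $0$, $1$, or $-1$. The \textbf{weight} of a row is the number of its nonzero entries.
In this case, $FF^T$ is a real $\TE(r)$ matrix whose diagonal entries are the row weights. The sum of the row
weights is $r$ times the number of columns. Direct sums of signed frames with bound $r$ are again signed frames with bound $r$.

\begin{lem} \label{double}
Let $F$ be a signed frame with bound $r$ and rows $x_1,\ldots,x_m$, $y_1,\ldots,y_m$. Suppose that all $x_j$ have weight $a$
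and all $y_j$ have weight $a'$, where $|a-a'|\le1$. Then there is a signed frame with bound $2r$ and constant row weight $a+a'$
whose number of rows is $m$ times a power of $2$.
\end{lem}

\begin{proof}
Let $N>2m$ be a power of $2$. Let $\tilde F$ be the direct sum of $N$ copies of $F$, indexed by $\Z_N$, and write
$x_{j,g}$ and $y_{j,g}$ for the rows of copy $g$. The pairs
$$
\{x_{j,g},\,y_{j,g+j}\},\qquad 1\le j\le m,\quad g\in\Z_N,
$$
partition the rows of $\tilde F$. Such a pair involves the two distinct copies $g$ and $g+j$. As $1\le j<N/2$, the set
$\{g,g+j\}$ determines $j$ and $g$. Hence two different pairs involve at most one common copy.

\medskip

Rows from different copies have disjoint supports. So the two rows of a pair are orthogonal, and at most one of the
four inner products between two different pairs is nonzero. Thus $\tilde F\tilde F^T$, with its indices ordered by pairs,
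satisfies the assumptions of Theorem \ref{blocks} for $K=2$. Set
$$
F'=(I\otimes H)\tilde F,\qquad H=\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
$$
This replaces each pair of rows by their sum and difference. Hence $F'$ has entries in $\{0,1,-1\}$ and $2mN$ rows,
all of weight $a+a'$. We have $(F')^TF'=2rI$, and the off-diagonal entries of $F'(F')^T$ lie in $\{0,1,-1\}$
by Theorem \ref{blocks}.
\end{proof}

\begin{lem} \label{dyadic}
Let $b$ be a power of $2$ and let $1\le a\le b$. There is a signed frame with bound $b$ and constant row weight $a$ whose
number of rows is a power of $2$.
\end{lem}

\begin{proof}
For $a=1$, take a single column of $b$ ones. This includes the case $b=1$, and we proceed by induction on $b$. If $a\ge2$, then
$1\le\lfloor a/2\rfloor\le\lceil a/2\rceil\le b/2$. So there are signed frames with bound $b/2$ and row weights
$\lfloor a/2\rfloor$ and $\lceil a/2\rceil$, respectively, whose numbers of rows are powers of $2$. Replacing the smaller one by a
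direct sum of copies of itself, we can assume that these numbers agree. Now apply Lemma \ref{double} to the direct sum of the two frames.
\end{proof}

\begin{lem} \label{pair}
Let $b$ be a power of $2$, let $1\le a<b$, and set $p=a+b$. There are real $\TE(2p)$ matrices with constant diagonal $2a+1$ and
$2a$, respectively, whose orders are of the form $2^sp$.
\end{lem}

\begin{proof}
We use a standard recursion for weighing matrices, familiar from \cite{hua}. Set $W_1=(1)$ and
$$
W_{j+1}=\begin{pmatrix}W_j&I\\I&-W_j\end{pmatrix}.
$$
Then $W=W_a$ is symmetric, has entries in $\{0,1,-1\}$, and satisfies $W^2=aI$. Its order $w$ is a power of $2$.

\medskip

Let $F$ be a signed frame with bound $b$, with $m$ rows and $c$ columns. Define
$$
F^+=\begin{pmatrix}F\otimes I_w\\ I_c\otimes W\end{pmatrix}.
$$
We have $(F^+)^TF^+=(b+a)I$ and
$$
F^+(F^+)^T=\begin{pmatrix}FF^T\otimes I_w&F\otimes W\\ F^T\otimes W&aI\end{pmatrix}.
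$$
Hence $F^+$ is a signed frame with bound $p$. Its first $mw$ rows inherit their weights from $F$, and its last $cw$ rows have weight $a$.

\medskip

By Lemma \ref{dyadic}, there are signed frames $F_0$ and $F_1$ with bound $b$ and row weights $a$ and $a+1$. Taking direct sums, we can
assume that both have $m$ rows, where $m\ge b$ is a power of $2$. They have $ma/b$ and $m(a+1)/b$ columns, respectively.
Set $z=mw/b$, which is a power of $2$. Then $F_0^+$ has $zp$ rows, all of weight $a$, while $F_1^+$ has $zb$ rows of weight $a+1$
and $z(a+1)$ rows of weight $a$.

\medskip

The direct sum of $p$ copies of $F_1^+$ and $b-a-1$ copies of $F_0^+$ therefore has $zbp$ rows of weight $a+1$ and
$$
pz(a+1)+(b-a-1)zp=zbp
$$
rows of weight $a$. Lemma \ref{double} turns it into a signed frame with bound $2p$ and row weight $2a+1$. Applied to
$F_0^+\oplus F_0^+$, the same lemma gives a signed frame with bound $2p$ and row weight $2a$. In both cases, the number of rows
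is $p$ times a power of $2$. The Gram matrices of the rows of these two frames are the required matrices.
\end{proof}

\medskip

\begin{cor} \label{real}
Let $b$ be a power of $2$ and let $p$ be a prime with $b<p<2b-1$. Set
$$
u=2(p-b)+1,\qquad v=2b-1.
$$
There are coprime integers $c$ and $N\geq 1$ such that, for every sufficiently large prime $q\equiv c\pmod N$, a real $\ETF(d,n)$ exists with
$$
d=\frac{(uK-1)(uvK+u-v)}{2p},\qquad n=K(uvK+u-v),\qquad K=q+1.
$$
\end{cor}

\begin{proof}
The assumptions imply that $b\ge4$, that $p$ and $a=p-b$ are odd, and that $a+1<b$. Hence $u=2a+1$ satisfies $3\le u<p$, and we have $u+v=2p$.
By Lemma \ref{pair}, there are real $\TE(2p)$ matrices $M_0$ and $M'$ with constant diagonals $u$ and $u-1$.
Let $N=2^sp$ be a common multiple of $4$ and of the orders of these two matrices.

\medskip

As $u$ and $v$ are odd and not divisible by $p$, there is an integer $K_0$ with
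\begin{equation} \label{cong}
uvK_0\equiv v-u\pmod N.
\end{equation}
Since $v-u=2(b-a-1)$ is divisible by $4$, so is $K_0$. Reducing (\ref{cong}) modulo $p$ and using $v\equiv-u\pmod p$, we get
$uK_0\equiv2\pmod p$. As $3\le u<p$, this implies $K_0\not\equiv1\pmod p$. Thus $c=K_0-1$ is coprime to $N$ and $c\equiv3\pmod4$.

\medskip

Let $q\equiv c\pmod N$ be a large prime and $K=q+1$. By Paley's theorem, there is a real Hadamard matrix of order $K$.
By (\ref{cong}), the number $L=uvK+u-v$ is divisible by $N$. So we can take $M_1$ to be a direct sum of copies of $M'$ with total order $L$.
The assumptions of Theorem \ref{main} hold with $\eps=-1$ and $t=0$, and the assertion follows.
\end{proof}

\medskip

\begin{remark} \rm
The first case is $b=4$, $p=5$. It gives real frames with $d=(3K-1)(21K-4)/10$ and $n=K(21K-4)$, whose redundancy tends to $10/3$.
By the standard correspondence \cite{wal}, each frame in Corollary \ref{real} is equivalent to a regular two-graph on $n$ points.
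\end{remark}

\medskip

\begin{cor} \label{dense}
Let $0<\delta<1$ and $\eta>0$. For every sufficiently large $x$, there is a real $\ETF(d,n)$ with
$$
x\le n\le(1+\eta)x\quad\text{and}\quad |d/n-\delta|<\eta.
$$
In particular, every real number $\rho>1$ is a limit of redundancies of real equiangular tight frames whose dimensions tend to infinity.
\end{cor}

\begin{proof}
By Remark \ref{naimark}, we can assume $\delta\le1/2$. After changing $\delta$ slightly and decreasing $\eta$, we can assume $\delta<1/2$.
Then $\theta=1/(1-\delta)$ satisfies $1<\theta<2$. By the prime number theorem, there are primes $p$ with $p/b\to\theta$ as $b$
runs through the powers of $2$. For large $b$, these satisfy $b<p<2b-1$. In the notation of Corollary \ref{real},
$$
\frac{u}{2p}=1-\frac{2b-1}{2p}\longrightarrow 1-\frac1\theta=\delta.
$$
Fix $b$ and $p$ with $|u/(2p)-\delta|<\eta/2$. As $q\to\infty$, the frames of Corollary \ref{real} satisfy $d/n\to u/(2p)$ and $n/q^2\to uv$.
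By the prime number theorem for arithmetic progressions, the quotient of consecutive primes $q\equiv c\pmod N$ tends to $1$.
So the quotient of consecutive values of $n$ also tends to $1$, which proves the assertion.
\end{proof}


\section{Necessary Conditions}
We now compare the construction with two necessary conditions: the Welch bound and the integrality of the dimension.
Let $\mu_\R(d,n)$ and $\mu_\C(d,n)$ denote the smallest coherence of $n$ unit vectors in $\R^d$ and $\C^d$, respectively. Then
\begin{equation} \label{lower}
\beta(d,n)\le\mu_\C(d,n)\le\mu_\R(d,n).
\end{equation}

\begin{thm} \label{sharp}
Let $1<\rho<\infty$. If $d\to\infty$ and $n/d\to\rho$, then
$$
\sqrt d\,\mu_\R(d,n)\longrightarrow\sqrt{1-1/\rho}\quad\text{and}\quad\sqrt d\,\mu_\C(d,n)\longrightarrow\sqrt{1-1/\rho}.
$$
That is, both quantities $\mu_\R(d,n)$ and $\mu_\C(d,n)$ are equal to $(1+o(1))\beta(d,n)$.
\end{thm}

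\begin{proof}
Set $\delta=1/\rho$. We have $d\,\beta(d,n)^2\to1-\delta$. In view of (\ref{lower}), it suffices to bound $\mu_\R(d,n)$ from above.

\medskip

Fix $\eta$ with $0<\eta<\delta/4$. Apply Corollary \ref{dense} with $x=n$ and with $\delta-3\eta$ in place of $\delta$.
For large $d$, we obtain a real $\ETF(d',n')$ with
$$
n\le n'\le(1+\eta)n\quad\text{and}\quad\delta-4\eta<d'/n'<\delta-2\eta.
$$
For large $d$, it follows that
$$
(\delta-4\eta)n<d'<(\delta-2\eta)(1+\eta)n<(\delta-\eta)n\le d.
$$
Embed $\R^{d'}$ into $\R^d$ and keep $n$ of the $n'$ vectors. This gives
$$
d\,\mu_\R(d,n)^2\le\frac{d}{d'}\cdot\frac{n'-d'}{n'-1}\le\frac{d}{(\delta-4\eta)n}\cdot\frac{(1-\delta+4\eta)n'}{n'-1}.
$$
The right hand side tends to $\delta(1-\delta+4\eta)/(\delta-4\eta)$. Letting $\eta\to0$ completes the proof.
\end{proof}

\medskip

We turn to integrality. Let $\nu_2(x)$ be the exponent of $2$ in the positive integer $x$.

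\begin{lem} \label{integral}
Let $K\ge3$. The number $d$ in $(\ref{param})$ is an integer if and only if
\begin{equation} \label{div}
u(uK+\eps)(uK+2\eps)\equiv0\pmod r.
\end{equation}
If $(\ref{div})$ holds and $4$ divides $K$, then $\nu_2(r)\le\nu_2(u)+1$.
\end{lem}

\begin{proof}
As $v\equiv-u\pmod r$, we have $L\equiv-u(uK+2\eps)\pmod r$. This proves the first assertion. If $4$ divides $K$, then $uK+\eps$ is odd and
$uK+2\eps\equiv2\pmod4$, which gives the second.
\end{proof}

\medskip

\begin{remark} \rm
The order of a real Hadamard matrix is $1$, $2$, or a multiple of $4$. So, by Lemma \ref{integral}, the real case of
Theorem \ref{main} can only apply with $r$ a power of $2$ if $u=r/2$. This is why Lemma \ref{dyadic} alone does not suffice for
Corollary \ref{dense}, and why we passed to the bound $2p$ in Lemma \ref{pair}.
\end{remark}

\medskip

For $u=1$ and $\eps=-1$, the parameters (\ref{param}) are those of Result \ref{steiner}. For $u=1$ and $\eps=1$, they are those of the frames of type
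$(k,-1,S)$ in \cite{fj}, with $k=r$ and $S=K+1$. In this case, (\ref{div}) is the only obstruction for large $S$.

\begin{thm} \label{negative}
Let $k\ge3$ be an integer. For every sufficiently large integer $S$, an $\ETF(d,n)$ with
$$
d=\frac{S((k-1)S-1)}{k}\quad\text{and}\quad n=(S-1)((k-1)S-1)
$$
exists if and only if $k$ divides $S(S+1)$.
\end{thm}

\begin{proof}
Set $u=1$, $v=k-1$, $\eps=1$, and $K=S-1$. Then $r=k$ and $L=(k-1)S-1$, so $d$ and $n$ are given by (\ref{param}).
By Lemma \ref{integral}, the number $d$ is an integer if and only if $k$ divides $S(S+1)$. This proves necessity.

\medskip

Conversely, suppose that $d$ is an integer, that is,
\begin{equation} \label{neg1}
L(K+1)\equiv0\pmod k.
\end{equation}
Let $M_0$ be the all-one matrix of order $m_0=k$. It is a $\TE(k)$ matrix with constant diagonal $1$.
For $j\in\{2,3\}$, let $F_j$ be the matrix with two columns whose rows are
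$$
(1,\zeta_j^s),\qquad s=0,\ldots,j-1,
$$
together with $k-j$ rows $(1,0)$ and $k-j$ rows $(0,1)$. Then $F_j^*F_j=kI$. Moreover, $1+\zeta_2=0$ and $|1+\zeta_3|=|1+\zeta_3^2|=1$.
Hence $A_j=F_jF_j^*$ is a $\TE(k)$ matrix of order less than $2k$. Its diagonal consists of $j$ entries $2$ and $2(k-j)$ entries $1$.

\medskip

Write $L=j_1+\cdots+j_c$ with all $j_i\in\{2,3\}$, and set $M_1=A_{j_1}\oplus\cdots\oplus A_{j_c}$. The diagonal of $M_1$ has $L$ entries $2$ and
$t=2kc-2L$ entries $1$. By (\ref{neg1}),
$$
L(K-1)-t=L(K+1)-2kc\equiv0\pmod k.
$$
Thus the assumptions of Theorem \ref{main} hold with $m=2k$. With the Hadamard matrix (\ref{form}) for $U=\Z_K$, that theorem gives the required frame
for all sufficiently large $S$.
\end{proof}


\begin{thebibliography}{99}

\bibitem{bklo} B.~Barber, D.~K\"uhn, A.~Lo, D.~Osthus: Edge-decompositions of graphs with high minimum degree.
\textit{Adv. Math.} \textbf{288} (2016), 337--385.

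\bibitem{che} Y.~Q.~Chen: On the existence of abelian Hadamard difference sets and a new family of difference sets.
\textit{Finite Fields Appl.} \textbf{3} (1997), 234--256.

\bibitem{ds} T.~Do Duc, B.~Schmidt: Bilinear forms on finite abelian groups and group-invariant Butson Hadamard matrices.
\textit{J. Combin. Theory Ser. A} \textbf{166} (2019), 337--351.

\bibitem{fj} M.~Fickus, J.~Jasper: Equiangular tight frames from group divisible designs.
\textit{Des. Codes Cryptogr.} \textbf{87} (2019), 1673--1697.

\bibitem{fjm} M.~Fickus, J.~Jasper, D.~G.~Mixon: Packings in real projective spaces.
\textit{SIAM J. Appl. Algebra Geom.} \textbf{2} (2018), 377--409.

\bibitem{tre} M.~Fickus, J.~Jasper, D.~G.~Mixon, J.~Peterson: Tremain equiangular tight frames.
\textit{J. Combin. Theory Ser. A} \textbf{153} (2018), 54--66.

\bibitem{may} M.~Fickus, B.~R.~Mayo: Mutually unbiased equiangular tight frames.
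\textit{IEEE Trans. Inform. Theory} \textbf{67} (2021), 1656--1667.

\bibitem{tab} M.~Fickus, D.~G.~Mixon: Tables of the existence of equiangular tight frames. arXiv:1504.00253.

\bibitem{fmt} M.~Fickus, D.~G.~Mixon, J.~C.~Tremain: Steiner equiangular tight frames.
\textit{Linear Algebra Appl.} \textbf{436} (2012), 1014--1027.

\bibitem{gs} J.~M.~Goethals, J.~J.~Seidel: Strongly regular graphs derived from combinatorial designs.
\textit{Canad. J. Math.} \textbf{22} (1970), 597--614.

\bibitem{gus} T.~Gustavsson: \textit{Decompositions of large graphs and digraphs with high minimum degree}.
Ph.D.\ thesis, University of Stockholm, 1991.

\bibitem{hua} H.~Huang: Induced subgraphs of hypercubes and a proof of the Sensitivity Conjecture.
\textit{Ann. of Math.} \textbf{190} (2019), 949--955.

\bibitem{mcf} R.~L.~McFarland: A family of difference sets in non-cyclic groups.
\textit{J. Combin. Theory Ser. A} \textbf{15} (1973), 1--10.

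\bibitem{pal} R.~E.~A.~C.~Paley: On orthogonal matrices. \textit{J. Math. Phys.} \textbf{12} (1933), 311--320.

\bibitem{str} T.~Strohmer, R.~W.~Heath: Grassmannian frames with applications to coding and communication.
\textit{Appl. Comput. Harmon. Anal.} \textbf{14} (2003), 257--275.

\bibitem{wal} S.~Waldron: On the construction of equiangular frames from graphs.
\textit{Linear Algebra Appl.} \textbf{431} (2009), 2228--2242.

\bibitem{wel} L.~R.~Welch: Lower bounds on the maximum cross correlation of signals.
\textit{IEEE Trans. Inform. Theory} \textbf{20} (1974), 397--399.

\bibitem{wil} R.~M.~Wilson: An existence theory for pairwise balanced designs III: Proof of the existence conjectures.
\textit{J. Combin. Theory Ser. A} \textbf{18} (1975), 71--79.

\bibitem{wvd} P.~Wissing, E.~R.~van Dam: Unit gain graphs with two distinct eigenvalues and systems of lines in complex space.
\textit{Discrete Math.} \textbf{345} (2022), 112827.

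\bibitem{wb} P.~Wocjan, T.~Beth: New construction of mutually unbiased bases in square dimensions.
\textit{Quantum Inf. Comput.} \textbf{5} (2005), 93--101.

\end{thebibliography}

\end{document}
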